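\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fe}{\mathfrak e}
\newcommand{\se}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eP}{e_{\rm P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sub}[2]{\medskip\noindent #1.\ \textbf{#2.}}

\begin{document}

\title{\textbf{Optical excitation of the strongly coupled polaron: Franck--Condon spectrum and random Landau--Pekar dynamics}}
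\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the absorption of light by the Fr\"ohlich polaron at large coupling $\alpha$, and the motion that follows it. We first show that the optical conductivity of the exact ground state converges to the Franck--Condon spectrum of Pekar's theory. Each line, magnified by $\alpha$, converges to the spectral distribution of an explicit Gaussian random matrix, and the first line is not Gaussian. We then determine the dynamics for times of order $\alpha^2$ when the electron in the Pekar state is lifted to its first excited level. In this case no solution of the Landau--Pekar equations approximates the quantum evolution. The phonon fluctuations select a random axis $n$, and the system follows the adiabatic Landau--Pekar trajectory that is symmetric about this axis. We compute the law of $n$. For a polaron excited by light of polarization $\se$ it is $3|n\cdot\se|^2dn$.
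\end{abstract}

\noindent MSC class: 81Q05, 81Q15, 82C10\\
Keywords: Fr\"ohlich polaron, strong coupling limit, optical conductivity, effective dynamics, Jahn--Teller effect

\section{Introduction and Main Results}

\noindent 1.1.\ \textbf{The model.} An electron coupled to the optical phonons of a polar crystal is described on $\mathscr H=L^2(\R^3)\otimes\F$, with $\F$ the bosonic Fock space over $L^2(\R^3)$, by the Fr\"ohlich Hamiltonian. We use the strong coupling units of \cite{Mit} and the position representation for the phonons. Then
\begin{equation}
H=p^2+\alpha^{-2}N+\alpha^{-1}\phi(G_x),\qquad G_x(y)=(2\pi^3)^{-1/2}|x-y|^{-2},
\end{equation}
where $p=-i\nabla_x$, $N$ is the number operator and $\phi(f)=a(f)+a^*(f)$. The operator is defined through its quadratic form \cite{LY}. In these units a phonon period has length $2\pi\alpha^2$.

For electron wave functions $\psi,\psi'$ and a classical field $z\in L^2(\R^3)$ let
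\[
\sigma(\psi,\psi')=\int\overline{\psi(x)}\psi'(x)\,G_x\,dx,\qquad \sigma(\psi)=\sigma(\psi,\psi),\qquad h_z=p^2+2\re\la G_x,z\ra .
\]
On normalized functions, the Pekar functional $\mathcal E(\psi)=\|p\psi\|^2-\|\sigma(\psi)\|^2$ has a positive, radially decreasing minimizer $\varphi_0$, unique up to translations and a phase \cite{Lieb}. We set $\eP=\mathcal E(\varphi_0)$, $f_0=\sigma(\varphi_0)$ and $h=h_{-f_0}-\eP+\|f_0\|^2$. Thus $h\ge0$ and $h\varphi_0=0$. With the Weyl operators $W(f)=e^{a^*(f)-a(f)}$ and $W_0=W(-\alpha f_0)$ we have
\begin{equation}\label{shift}
\widetilde H:=W_0^*HW_0-\eP=h+\alpha^{-2}N+\alpha^{-1}\phi(G_x-f_0).
\end{equation}
The operator $N_0=W_0NW_0^*$ counts the fluctuations around Pekar's field.

Let $R$ be the inverse of $h$ on $\{\varphi_0\}^\perp$, extended by zero. Define $K$ on real functions by $\la f,Kf\ra=4\la g\varphi_0,Rg\varphi_0\ra$, where $g(x)=\la G_x,f\ra$. This operator is trace class, $0\le K\le1$, and $\ker(1-K)$ is spanned by the derivatives $\partial_jf_0$; see \cite{Len} and \cite[Sec.~1.2]{MMS}.

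The dynamics as $\alpha\to\infty$ is usually compared with the Landau--Pekar equations
\begin{equation}\label{LP}
i\partial_t\psi=h_z\psi,\qquad i\alpha^2\partial_tz=z+\sigma(\psi).
\end{equation}
For general initial states $\psi\otimes W(\alpha z)\Omega$, with $\Omega$ the vacuum, they were derived for $t=o(\alpha)$ \cite{FS,FG}. For $\varphi_0\otimes W_0\Omega$ they hold for $t=o(\alpha^2)$ \cite{Gri}. Mitrouskas \cite{Mit} reached times of order $\alpha^2$ by letting the fluctuations evolve with the quadratic Hamiltonian $N-A$, where
\[
A=\la\varphi_0,\phi(G_x)R\phi(G_x)\varphi_0\ra_{L^2}.
\]
The extensions to nonstationary fields are \cite{LRSS,LMRSS}. In all these results beyond $t=o(\alpha)$, the electron is in the ground state of $h_z$.

An optical experiment observes the opposite situation, since light lifts the electron out of its ground state. Let $H(P)$ be the fiber of $H$ at total momentum $P$. It acts on $\F$, where $p$ stands for $P$ minus the phonon momentum. The number $E_\alpha=\inf\operatorname{spec}H$ is a simple isolated eigenvalue of $H(0)$ \cite{Mol,Miy}. Let $\Psi_\alpha$ be the normalized eigenvector, and let
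\[
\mu_\alpha=\text{the spectral measure of }H(0)-E_\alpha\text{ in the vector }p_1\Psi_\alpha .
\]
By Kubo's formula, the optical conductivity at zero temperature and frequency $\omega>0$ is proportional to $\omega^{-1}\mu_\alpha(d\omega)$.

The shape of $\mu_\alpha$ at large $\alpha$ is an old question in polaron physics. The Franck--Condon principle states that the lattice is frozen while the photon is absorbed. For a nondegenerate level it predicts a Gaussian line \cite{Pek,HR,Lax}. A competing peak, due to a relaxed excited state at lower frequency, was proposed in \cite{KED}. Numerical and approximate calculations favour the Franck--Condon peak at large $\alpha$ \cite{Mis,DeF,KD}. The rigorous work that we know of concerns the bottom of the spectrum \cite{FSei,BS,MMS,Bro} or imaginary time \cite{MV}.

We answer two questions: what is the absorption spectrum at strong coupling, and how does the polaron move after it has been excited?

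\sub{1.2}{Effective dynamics} Let $\Delta>0$ be a discrete eigenvalue of $h$, with spectral projection $\Pi$ and a real orthonormal basis $(\psi^a)$ of eigenfunctions. Set
\[
F^{ab}=\sigma(\psi^a,\psi^b)-\delta_{ab}f_0,\qquad \fj=\operatorname{span}_\R\{F^{ab}\},\qquad M(q)=\big(\la q,F^{ab}\ra\big)_{ab}\quad(q\in\fj).
\]
We write $\F=L^2(\fj,dq)\otimes\F_\perp$, in such a way that $\phi(f)=\la q,f\ra$ for $f\in\fj$. Then $\Pi\phi(G_x-f_0)\Pi=M(q)$. So $M(q)$ describes how the fluctuations shift and split the level.

We call $\Delta$ a \emph{triplet} if its eigenfunctions are exactly the functions $\psi^n=\sum_{a=1}^3n_a\psi^a$, $n\in\mathbb C^3$, where $\psi^a(x)=x_a\varrho(|x|)$ for a fixed real $\varrho$. For a real unit vector $n$ let $F_n=\sum n_an_bF^{ab}$. We identify $n$ with $-n$ and call it an \emph{axis}. The uniform probability measure on axes is denoted by $dn$.

The effective dynamics is the adiabatic limit of \eqref{LP} in the slow time $s=t/\alpha^2$:
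\begin{equation}\label{ad}
i\dot z=z+\sigma(\psi),\qquad h_z\psi=\lambda\psi,\qquad\|\psi\|=1 .
\end{equation}
At a triplet this problem has a whole family of solutions with the same initial field.

\begin{proposition}\label{prop}
The first excited level of $h$ is a triplet, and $\Pi p_1\varphi_0\ne0$ for it. For every triplet $\Delta$ there is a maximal $T\in(0,\infty]$ with the following property. For each axis $n$, \eqref{ad} has a smooth solution $(z_n(s),\psi_n(s),\lambda_s)$ on $[0,T)$, with $\psi_n(s)$ real, such that
\begin{itemize}
\item $z_n(0)=-f_0$ and $\psi_n(0)=\psi^n$;
\item $z_n(s)$ is invariant under all orthogonal maps that preserve the axis;
\item $\lambda_s$ is a simple isolated eigenvalue of $h_{z_n(s)}$ for $0<s<T$.
\end{itemize}
The solutions are rotations of each other and satisfy $\lambda_s+\|z_n(s)\|^2=\eP+\Delta$. For $0<s<T$ the map $n\mapsto z_n(s)$ is continuous and injective.
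\end{proposition}

\sub{1.3}{Main results} Let $\mu$ be the spectral measure of $h$ in the vector $p_1\varphi_0$. The space $\fj$ is orthogonal to $\ker(1-K)$, because $-2\la\partial_jf_0,F^{ab}\ra=\la\psi^a,[\partial_j,h]\psi^b\ra=0$. Hence there is a centered Gaussian measure $\rho_K$ on $\fj$ with covariance $\la f,(1-K)^{-1/2}f'\ra$.

\begin{theorem}\label{thmA}
As $\alpha\to\infty$ the following holds.
\begin{itemize}
\item[(a)] $\mu_\alpha\to\mu$ and $\omega^{-1}\mu_\alpha\to\omega^{-1}\mu$, weakly as finite measures on $[0,\infty)$.
\item[(b)] For every discrete eigenvalue $\Delta>0$ of $h$ and every $g\in C_c(\R)$,
\[
\int g\big(\alpha(\omega-\Delta)\big)\,\mu_\alpha(d\omega)\longrightarrow\int\big\la\Pi p_1\varphi_0,\,g(M(q))\,\Pi p_1\varphi_0\big\ra\,\rho_K(dq).
\]
\end{itemize}
\end{theorem}

Part (a) is the Franck--Condon principle. In particular, no positive fraction of the oscillator strength remains below the first Franck--Condon line, where a relaxed excited state would lie. Part (b) gives the shape of each line. In units of the phonon frequency, the line sits at $\alpha^2\Delta$ and has a width of order $\alpha$. The width involves the softened phonon frequencies $\sqrt{1-K}$ instead of the bare frequency $1$.

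\begin{corollary}\label{corA}
For a triplet, the limit in (b) is $\mu(\{\Delta\})$ times the law of a uniformly chosen eigenvalue of the centered Gaussian $3\times3$ matrix with
\[
\E\,M_{ab}M_{cd}=c_1(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})+c_2\delta_{ab}\delta_{cd},
\]
where $c_1=\la F^{12},(1-K)^{-1/2}F^{12}\ra>0$ and $c_2=\la F^{11},(1-K)^{-1/2}F^{22}\ra$. This law has variance $4c_1+c_2$ and fourth cumulant $-10c_1^2$. So it is not Gaussian.
\end{corollary}

We turn to the dynamics. For a triplet, $M(q)$ has simple eigenvalues for almost every $q$. We denote its principal axes by $n_1(q),n_2(q),n_3(q)$.

\begin{theorem}\label{thmB}
Let $\Delta$ be a triplet and $\se\in\mathbb C^3$ a unit vector. Let $\eta_\alpha\in\F$ be normalized. Assume that $\|\one(N>\alpha^{1/100})\eta_\alpha\|\to0$ and that the reduced density matrix of $\eta_\alpha$ on $L^2(\fj)$ converges in trace norm. (Any $\alpha$-independent vector is admissible.) Let $\rho$ be the limiting law of $q$, and define the probability measure on axes
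\[
\nu=\int\rho(dq)\sum_{j=1}^3|n_j(q)\cdot\se|^2\,\delta_{n_j(q)} .
\]
Let $0<s<T$ and $\Psi=e^{-i\alpha^2sH}\,\psi^\se\otimes W_0\eta_\alpha$. Then, for every bounded operator $B$ on $L^2(\R^3)$ and every $f\in L^2(\R^3)$,
\begin{equation}\label{main}
\lim_{\alpha\to\infty}\big\la\Psi,B\otimes e^{i\phi(f)/\alpha}\,\Psi\big\ra=\int\nu(dn)\,\la\psi_n(s),B\psi_n(s)\ra\,e^{2i\re\la f,z_n(s)\ra}.
\end{equation}
\end{theorem}

The next corollary applies this to an optically excited polaron. We call a family of normalized vectors $\Phi_\alpha\in\mathscr H$ a \emph{localized ground state} if
\begin{equation}\label{lgs}
\la\Phi_\alpha,H\Phi_\alpha\ra\le E_\alpha+o(\alpha^{-2}),\qquad\la\Phi_\alpha,N_0\Phi_\alpha\ra=O(\alpha^{1/200}\ln\alpha).
\end{equation}
Lemma \ref{lem1} constructs such a family from $\Psi_\alpha$.

\begin{corollary}\label{corB}
In Theorem \ref{thmB}, the reduced density matrix of the electron converges in trace norm to $\int\nu(dn)|\psi_n(s)\ra\la\psi_n(s)|$, and this is never a pure state. If $\rho$ is rotation invariant, for instance if $\eta_\alpha=\Omega$, then
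\[
\nu(dn)=3|n\cdot\se|^2\,dn .
\]
For the first excited level, \eqref{main} holds with this $\nu$ also when the initial state is the normalized vector $\Pi(\se\cdot p)\Phi_\alpha$, for any localized ground state $\Phi_\alpha$.
\end{corollary}

Every solution of \eqref{LP} assigns a pure state to the electron. So these equations fail for the excited polaron, although its initial field is coherent. Moreover, the limit \eqref{main} depends on the fluctuation state $\eta_\alpha$, which is invisible on the macroscopic scale at $s=0$. Fluctuations of relative size $\alpha^{-1}$ are amplified to a random distortion of order one.

\begin{remark}
The mechanism is the Jahn--Teller effect. A semiclassical formula of the type (b) for triply degenerate levels was proposed for impurity centers in \cite{TI}, and the effect enters the approximate polaron calculation \cite{KD}. Rigorous results on conical level crossings in finite dimensions, such as \cite{Hag,FKG,LT}, treat waves that reach the crossing with nonzero velocity. Our state starts at rest on the crossing, where the classical flow is not unique. For related questions in the case of scalar conical potentials see \cite{FGL}.
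\end{remark}

\begin{remark}
Theorem \ref{thmA} does not resolve single phonon sidebands, which would lie on the scale $\alpha^{-2}$. Theorem \ref{thmB} does not treat electrons excited into the continuum, and we make no claim for $s\ge T$.
\end{remark}

\sub{1.4}{Notation} We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\alpha$, and we take $\alpha$ large. We put $\la X\ra_\Phi=\la\Phi,X\Phi\ra$ and $\|\Phi\|_{\pm1}=\|(1+p^2)^{\pm1/2}\Phi\|$. The norm $\|\Phi\|_\cQ^2=\|\Phi\|_1^2+\alpha^{-2}\la N\ra_\Phi$ is equivalent to the form norm of $H$, uniformly in $\alpha$, and $\|\cdot\|_{\cQ^*}$ is its dual norm. We use the same notation in the fiber. The phrase ``$X\le c$ on $\Phi$'' means $\one(X\le c)\Phi=\Phi$. We let $R_\Delta$ be the inverse of $h-\Delta$ on $\ker\Pi$, extended by zero. Finally we fix
\[
\delta=\tfrac1{100},\qquad \ell=\alpha^{\delta/2}\ln\alpha,\qquad m=\alpha^{3\delta/4},\qquad s_1=\alpha^{-1/2+\delta},\qquad r_0=(\ln\alpha)^{-2}.
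\]

\sub{1.5}{Sketch of the proofs} For Theorem \ref{thmA} we need the field fluctuations in the exact ground state. We localize the center of the polaron by a Gibbs weight on the translates of Pekar's field. A translation covariant center of the field is also the basic tool in \cite{BS,Bro}, where it is a regularized median. The logarithmic Sobolev inequality, combined with an inequality of Vitale for Gaussian processes, shows that the localized state contains few fluctuations. Second order perturbation theory, as in \cite{FSei}, then identifies it with the ground state of $N-A$. The line shape follows from an approximate resolvent.

The proof of Theorem \ref{thmB} follows three time scales. At $t\sim\alpha$ the electron decoheres in the eigenbasis of $M(q)$. Each branch then pushes the field in the direction that lowers its own eigenvalue. At $t\sim\alpha^{3/2}$ this eigenvalue passes through those below it, and the electron keeps its orbital. We describe both stages by one explicit wave function, which we compare with the true evolution through the first order corrector of \cite{Gri,Mit}.

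From $t=\alpha^2s_1$ on, we confine each branch near its classical trajectory by a Gronwall argument. The gap is then only of order $s^2$. A bound with a growth rate $C/s$ would lose a power of $\alpha$, so we need a Lyapunov function for which the terms of order $1/s$ cancel exactly. No adiabatic theorem is used. Conservation of energy alone keeps the electron on the correct level.

\section{Proofs}

\noindent 2.1.\ \textbf{Preliminary lemmas.} Following \cite{LY}, one writes $G_x=G^0_x+\operatorname{div}_xG^1_x$, where $G^0_x$ contains the momenta $|k|\le1$. The functions $G^0_x$ and $G^1_x$ are square integrable and depend H\"older continuously on $x$. Hence
\begin{equation}\label{LY}
\|\phi(G_x)\Phi\|_{-1}\lesssim\|(N+1)^{1/2}\Phi\|_1,\qquad |\la\phi(G_x)\ra_\Phi|\lesssim\|\Phi\|_1\|(N+1)^{1/2}\Phi\| .
\end{equation}
The same bounds hold for the creation and annihilation parts separately. They also hold for the part of $G_x$ orthogonal to $\fj$, with the number operator $N_\perp$ of $\F_\perp$ in place of $N$.

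The first two lemmas concern the ground state. They are proved in Section 2.4.

\begin{lemma}\label{lem1}
There is an isometry $J$ from the fiber $P=0$ into $\mathscr H$ such that $J\Psi_\alpha$ is a localized ground state and $\|(pJ-Jp)\psi\|\lesssim\alpha^{-2}\|\psi\|$. Moreover, for $\psi$ in the domain of $H(0)$ and $\Xi$ in the form domain of $H$,
\begin{equation}\label{comm}
|\la J\psi,H\Xi\ra-\la JH(0)\psi,\Xi\ra|\lesssim\alpha^{-\delta/2}\|\psi\|_\cQ\min\Big\{\|\Xi\|_\cQ,\ \alpha^{-1}\|(p^2+|x|+N_0+\ell)^{1/2}\Xi\|\Big\}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem2}
We have $E_\alpha=\eP+O(\alpha^{-2})$. If $\Phi_\alpha$ is a localized ground state, then there are normalized $\eta_\alpha$ with $N\le m$ on $\eta_\alpha$ and $\|\Phi_\alpha-\varphi_0\otimes W_0\eta_\alpha\|_1\to0$. The reduced density matrix of $\eta_\alpha$ on $L^2(\fj)$ converges in trace norm, and the limiting law of $q$ is $\rho_K$.
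\end{lemma}

For the other two lemmas, proved in Section 2.5, fix a triplet. By rotation invariance there are numbers $\kappa_1,\kappa_2$ with
\begin{equation}\label{kappa}
\la F^{ab},F^{cd}\ra=\tfrac{\kappa_1}2(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})+\kappa_2\delta_{ab}\delta_{cd}.
\end{equation}
Here $\kappa_1=2\|F^{12}\|^2>0$. Also $\sum_aF^{aa}\neq0$, since the $\psi^a$ vanish at the origin and $\varphi_0$ does not. Thus $M$ is a bijection from $\fj$ onto the real symmetric matrices. With $k=-i\nabla_q$ we have $N=k^2+\frac14|q|^2-3+N_\perp$.

Let $U\subset\fj$ be an open ball on whose closure $M(q)$ has simple eigenvalues. Let $\gamma(q)$ and $n(q)$ be a smooth choice of eigenvalue and unit eigenvector there, so that $\nabla\gamma=F_{n(q)}$. We call
\[
\Xi=\psi^{n(q)}\chi(q)\otimes\eta_\perp
\]
an \emph{elementary vector} under the following conditions. The function $\chi\in C_c^\infty(U)$ satisfies $|\chi|\lesssim1$, and each of its derivatives is bounded by a power of $\ln\alpha$. Moreover, $\|\eta_\perp\|\le1$ and $N_\perp\le\alpha^\delta$ on $\eta_\perp$. By \eqref{shift} and \eqref{LY}, the vector $\Psi=W_0\Xi$ then satisfies
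\begin{equation}\label{sharp}
\|\Psi\|_\cQ\lesssim1,\qquad\|(H-\eP-\Delta)\Psi\|_{\cQ^*}\lesssim\alpha^{-1+\delta}.
\end{equation}
These two bounds are preserved by $e^{-itH}$.

\begin{lemma}\label{lem3}
For an elementary vector $\Xi$ and a suitable phase $\vartheta$,
\[
\big\|e^{-i\alpha^2s_1\widetilde H}\Xi-e^{i\vartheta}e^{-is_1k^2/2}e^{-i\alpha s_1\gamma(q)}\Xi\big\|\lesssim\alpha^{-\delta}.
\]
\end{lemma}

We introduce the macroscopic variables $u=q/(2\alpha)$, $v=k/\alpha$, $\cN=\alpha^{-2}N$ and $\cN_\perp=\alpha^{-2}N_\perp$. The Lyapunov function is
\[
\cY_s=s^{-2}\big(\cN_\perp+|v|^2\big)+2s^{-4}|u|^2 .
\]

\begin{lemma}\label{lem4}
Let $T'<T$, let $n$ be an axis, and let $\Psi$ satisfy \eqref{sharp}. Put $\Phi_s=W(\alpha z_n(s))^*e^{-i\alpha^2sH}\Psi$. There is a constant $C$ such that for $s_1\le s\le T'$,
\[
\|\one(\cY_s>Cr_0^2)\Phi_s\|^2\le\|\one(\cY_{s_1}>r_0^2)\Phi_{s_1}\|^2+C\alpha^{-\delta/2}.
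\]
\end{lemma}

We record two facts about the trajectories. Since $\re\dot z_n(0)=0$, equation \eqref{ad} gives
\begin{equation}\label{taylor}
z_n(s)=-f_0-isF_n-\tfrac{s^2}2F_n+O(s^3).
\end{equation}
Next let $h_s=h_{z_n(s)}-\lambda_s$. By Proposition \ref{prop},
\begin{equation}\label{Hs}
\widehat H_s:=W(\alpha z_n(s))^*(H-\eP-\Delta)W(\alpha z_n(s))=h_s+\cN+\alpha^{-1}\phi\big(G_x+z_n(s)\big).
\end{equation}

\sub{2.2}{Proof of Theorem \ref{thmA}} Let $\eta_\alpha$ be the vector given by Lemma \ref{lem2} for $\Phi_\alpha=J\Psi_\alpha$. Put $\Theta=p_1\varphi_0\otimes\eta_\alpha$ and $\phi=\phi(G_x-f_0)$. By Lemmas \ref{lem1} and \ref{lem2},
\begin{equation}\label{Jp}
\|Jp_1\Psi_\alpha-W_0\Theta\|\to0 .
\end{equation}
We compute the Stieltjes transform of $\mu_\alpha$ at a point $\zeta_\alpha$, in two cases. Fix $\zeta\in\mathbb C\setminus\R$.

For part (a) we take $\zeta_\alpha=\zeta$, $\varkappa=1$ and $\Xi=(h-\zeta)^{-1}\Theta$. For part (b) we take $\zeta_\alpha=\Delta+\zeta/\alpha$, $\varkappa=\alpha$ and
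\[
\Xi=\alpha\Xi_0+\Xi_1,\qquad\Xi_0=(M(q)-\zeta)^{-1}\Pi\Theta,\qquad\Xi_1=R_\Delta(\Theta-\phi\,\Xi_0).
\]
In the second case $(h+\alpha^{-1}\phi-\zeta_\alpha)\Xi=\Theta+\alpha^{-1}(\phi-\zeta)\Xi_1$. The matrix $(M(q)-\zeta)^{-1}$ has bounded derivatives, so $\|(N+1)^j\Xi_0\|\lesssim m^j$ for each $j$. With \eqref{LY} and $E_\alpha-\eP=O(\alpha^{-2})$ we obtain, in both cases,
\begin{equation}\label{res}
\|\Xi\|\lesssim\varkappa,\qquad\|(H-E_\alpha-\zeta_\alpha)W_0\Xi-W_0\Theta\|_{-1}\lesssim m/\alpha .
\end{equation}

Let $\psi=(H(0)-E_\alpha-\overline{\zeta_\alpha})^{-1}p_1\Psi_\alpha$. Then $\|J\psi\|_1\lesssim\|\psi\|_\cQ\lesssim\varkappa$. We apply \eqref{comm} to $\psi$ and $W_0\Xi$. In case (a) we use the first bound. In case (b) we use the second bound for $\alpha\Xi_0$ and the first bound for $\Xi_1$. In both cases the result is $O(\varkappa\alpha^{-\delta/2}\sqrt m)=o(\varkappa)$. Together with \eqref{Jp} and \eqref{res}, this gives
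\begin{align*}
\int\frac{\mu_\alpha(d\omega)}{\omega-\zeta_\alpha}=\la J\psi,Jp_1\Psi_\alpha\ra&=\la J\psi,(H-E_\alpha-\zeta_\alpha)W_0\Xi\ra+o(\varkappa)\\
&=\la Jp_1\Psi_\alpha,W_0\Xi\ra+o(\varkappa)=\la\Theta,\Xi\ra+o(\varkappa).
\end{align*}

In case (a), $\la\Theta,\Xi\ra$ is the Stieltjes transform of $\mu$. The total masses converge by \eqref{Jp}, so $\mu_\alpha\to\mu$ weakly. In case (b), Lemma \ref{lem2} shows that $\alpha^{-1}\la\Theta,\Xi\ra$ converges to
\[
\int\big\la\Pi p_1\varphi_0,(M(q)-\zeta)^{-1}\Pi p_1\varphi_0\big\ra\,\rho_K(dq).
\]
Convergence of Stieltjes transforms implies vague convergence, which is (b).

It remains to exclude that $\omega^{-1}\mu_\alpha$ keeps mass near $\omega=0$. We have $H(P)=H(0)+2P\cdot p+P^2\ge E_\alpha$. Perturbation theory to second order in $P$ therefore gives $\mu_\alpha(\{0\})=0$ and $4\int\omega^{-1}d\mu_\alpha\le1$. On the other hand, $hx_1\varphi_0=-2ip_1\varphi_0$ gives $4\int\omega^{-1}d\mu=1$. Since $\mu$ is supported away from zero, the claim follows.\hfill$\square$

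\sub{2.3}{Proof of Theorem \ref{thmB}} Fix $s\in(0,T)$. Let $P_n$ be the projection onto $\psi_n(s)$, and let $\cN_n=W(\alpha z_n(s))\,\cN\,W(\alpha z_n(s))^*$. For a Borel set $D$ of axes define
\[
\mathsf P(D)=\sum_j\one_D(n_j(q))\,|\psi^{n_j(q)}\ra\la\psi^{n_j(q)}|,\qquad\Psi^D=e^{-i\alpha^2sH}W_0\,\mathsf P(D)\,\psi^\se\otimes\eta_\alpha .
\]
Then $\mathsf P$ is a projection valued measure on $\operatorname{ran}\Pi\otimes\F$, and $\|\Psi^D\|^2\to\nu(D)$. The measure $\nu$ is absolutely continuous because $\rho$ is.

\medskip\noindent\textbf{Concentration of a branch.} Let $\epsilon>0$ be small. Let $D$ be open, with $\|z_{n'}(s)-z_n(s)\|\le\epsilon$ for all $n'\in D$. We claim that
\begin{equation}\label{claim}
\|\one(\cN_n>4\epsilon^2)\Psi^D\|\to0,\qquad\limsup_{\alpha\to\infty}\|(1-P_n)\Psi^D\|\le C\epsilon\,\nu(D)^{1/2}.
\end{equation}
Up to an arbitrarily small error, the assumptions allow us to write $\eta_\alpha$ as a finite sum of products. In each product, the first factor in $L^2(\fj)$ does not depend on $\alpha$, and $N_\perp\le\alpha^\delta$ on the second factor. We may therefore replace $\mathsf P(D)\psi^\se\otimes\eta_\alpha$ by a fixed finite sum of elementary vectors, each with an $\alpha$-independent $\chi$ and with $n(q)\in D$ on $\operatorname{supp}\chi$.

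Let $\Xi$ be one of them, and put $w=r_0^3$. A smooth partition of unity on the sphere splits $\Xi$ into $O(w^{-2})$ elementary vectors $\Xi_i$ with the following properties: $|n(q)-n_i|\lesssim w$ on the support of $\Xi_i$ for some $n_i\in D$, and $\sum_i\|\Xi_i\|\lesssim w^{-1}$.

We apply Lemma \ref{lem4} to $W_0\Xi_i$ with the axis $n_i$. By Lemma \ref{lem3}, up to a phase and an error $O(\alpha^{-\delta})$, we have $\Phi_{s_1}=\mathcal U\Xi_i$ with
\[
\mathcal U=W\big(\alpha(z_{n_i}(s_1)+f_0)\big)^*e^{-is_1k^2/2}e^{-i\alpha s_1\gamma(q)} .
\]
By \eqref{taylor} and $\nabla\gamma=F_{n(q)}$,
\[
\mathcal U^*\frac v{s_1}\,\mathcal U=\frac v{s_1}+F_{n_i}-F_{n(q)}+O(s_1^2),\qquad
\mathcal U^*\frac u{s_1^2}\,\mathcal U=\frac u{s_1^2}+\frac v{2s_1}+\frac{F_{n_i}-F_{n(q)}}2+O(s_1).
\]
The modes in $\fj^\perp$ are shifted by $O(s_1^3)$. On $\Xi_i$, the operator $u/s_1^2$ is of size $\alpha^{-2\delta}$, while $v/s_1$ and $\cN_\perp/s_1^2$ are much smaller. Also $\|F_{n_i}-F_{n(q)}\|\lesssim w$ there. Hence $\|\cY_{s_1}\mathcal U\Xi_i\|\lesssim w^2\|\Xi_i\|+\alpha^{-\delta}$, and Lemma \ref{lem4} gives
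\[
\|\one(\cY_s>Cr_0^2)\Phi_s\|\lesssim w^2r_0^{-2}\|\Xi_i\|+\alpha^{-\delta/4}.
\]
The sum of the right side over $i$ is $O(wr_0^{-2}+w^{-2}\alpha^{-\delta/4})=o(1)$.

In the frame of $\Phi_s$, the operator $\cN_n$ equals $\cN+\alpha^{-1}\phi(d)+\|d\|^2$, where $d=z_{n_i}(s)-z_n(s)$. Since $s$ is fixed,
\[
\big\|(\cN_n-\|d\|^2)^j\,\one(\cY_s\le Cr_0^2)\big\|\le C_jr_0^j\qquad\text{for all }j.
\]
We take $j=7$ and recall that $\|d\|\le\epsilon$. The remaining part of each $\Phi_s$ thus has norm $O(r_0^7)$ in the subspace $\cN_n>4\epsilon^2$. There are $O(r_0^{-6})$ pieces, so the first claim in \eqref{claim} follows.

For the second claim, let $\Psi'$ be the evolved finite sum that approximates $\Psi^D$. It satisfies \eqref{sharp}. Let $g_0$ be smooth, equal to $1$ on $[0,4]$ and zero beyond $5$. Put $\Phi=g_0(\cN/\epsilon^2)W(\alpha z_n(s))^*\Psi'$. By the first claim, the cutoff changes the vector by $o(1)$. A field operator changes $\cN$ by $\alpha^{-2}$, so the commutator of the cutoff with $\widehat H_s$ is negligible, and $\|\widehat H_s\Phi\|_{-1}\to0$. Now \eqref{Hs} and \eqref{LY} give $\|h_s\Phi\|_{-1}\lesssim\epsilon\|\Phi\|_1+o(1)$. Since $\lambda_s$ is simple and isolated, we obtain $\|(1-P_n)\Phi\|_1\lesssim\epsilon\|\Phi\|+o(1)$. This proves \eqref{claim}.

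\medskip\noindent\textbf{Conclusion.} Let $\mathcal O=B\otimes e^{i\phi(f)/\alpha}$, and let $O(n)$ be the integrand in \eqref{main}. By \eqref{claim},
\begin{equation}\label{diag}
\limsup_{\alpha\to\infty}|\la\Psi^D,\mathcal O\Psi^D\ra-\nu(D)O(n)|\le C\epsilon\,\nu(D).
\end{equation}
Next let $D$ and $D'$ be open sets with disjoint closures. We show that $\la\Psi^D,\mathcal O\Psi^{D'}\ra\to0$. The map $n\mapsto z_n(s)$ is continuous and injective. After subdividing the two sets, up to null sets, we may therefore assume that \eqref{claim} applies to them with centers $n,n'$ such that $d=z_n(s)-z_{n'}(s)$ has norm larger than $10\epsilon$.

Put $X=\phi(d)/(2\alpha\|d\|)$ and $X_n=\re\la d,z_n(s)\ra/\|d\|$. For every $j$,
\[
\|(X-X_n)^j\one(\cN_n\le4\epsilon^2)\|\le(2\epsilon)^j+o(1).
\]
Letting $j\to\infty$ after $\alpha\to\infty$, we see that $\Psi^D$ lies asymptotically in the subspace $|X-X_n|\le3\epsilon$. The same holds for $\Psi^{D'}$ with $X_{n'}=X_n-\|d\|$. Since $\mathcal O$ changes $X$ only by $O(\alpha^{-2})$, the cross term tends to zero.

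Finally we choose finitely many open sets as in \eqref{claim}, with disjoint closures and total $\nu$-measure at least $1-\epsilon$. We sum \eqref{diag} over them and let $\epsilon\to0$. Since $O(n)$ is continuous, this gives \eqref{main}.\hfill$\square$

\sub{2.4}{Proofs of Lemmas \ref{lem1} and \ref{lem2}} We represent $\F$ as the $L^2$ space of a white noise $\xi$. Then $\phi(f)=\xi(f)$ for real $f$, and $N=\nabla^*\nabla$, where $\nabla$ is the gradient in $\xi$. We use three known inequalities.
\begin{itemize}
\item The logarithmic Sobolev inequality in its dual form \cite{Fed,Gro}: $N+U\ge-\frac12\ln\E\,e^{-2U}$ for a function $U(\xi)$.
\item Vitale's inequality \cite{Vit}: a bounded centered Gaussian process satisfies
\[
\E\exp\sup_t\big(X_t-\tfrac12\E X_t^2\big)\le\exp\big(\E\sup_tX_t\big).
\]
\item Coercivity of the Pekar functional \cite[Lemma 2.6]{FRS}: there is $c_0>0$ such that, for all normalized $\psi$,
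\[
\mathcal E(\psi)\ge\eP+c_0\inf_{y,\vartheta}\|\psi-e^{i\vartheta}\varphi_0(\cdot-y)\|_1^2 .
\]
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem1}]
\emph{Step 1: the isometry.} We view vectors in the fiber $P=0$ as functions $\psi(x,\xi)$ that are invariant under joint translations of $x$ and $\xi$, with $\|\psi\|^2=\E|\psi(0,\cdot)|^2$. Put $f_y=f_0(\cdot-y)$ and
\[
N_y=(\nabla+\alpha f_y)^*(\nabla+\alpha f_y)=N+\alpha\xi(f_y)+\alpha^2\|f_0\|^2 .
\]
With $\beta=\alpha^{1-\delta/2}$ and $L=\alpha^2$, define
\[
\theta_y(x,\xi)^2=Z^{-1}e^{-|x-y|/L-\beta\xi(f_y)},\qquad J\psi=\theta_0\psi,
\]
where $Z(x,\xi)$ is chosen so that $\int\theta_y^2dy=1$. By translation invariance, $J$ is an isometry. We write $[g]=\int\theta_y^2g(y)dy$. Then
\begin{equation}\label{grad}
|\nabla_x\theta_y|\le\theta_y/L,\qquad\nabla\theta_y=-\tfrac\beta2(f_y-[f])\theta_y .
\end{equation}
The first bound gives the claim on $pJ-Jp$. We put $\cV=[\|f_y-f_0\|^2]$ and $\cV'=[\|f_y-[f]\|^2]$. Both $\cV'$ and $\|f_0-[f]\|^2$ are at most $\cV$, and $\cV\lesssim1$.

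Let $\Lambda=[\alpha\xi(f_y)+\alpha|x-y|/(2\beta L)]$. Jensen's inequality gives
\[
[\ln(\theta_y^2e^{|x-y|/2L})]\ge-\ln\int e^{-|y|/2L}dy,
\]
that is, $\Lambda\le C\ell-(\alpha/\beta)\ln Z$. To bound $Z$ from below, we restrict its integral to a ball of radius $\alpha^{-2}$ around any point $y$ and apply Jensen's inequality again. With $\bar f_y$ the average of the $f_{y'}$ over this ball, we get
\begin{equation}\label{gibbs}
\Lambda\le\alpha\xi(\bar f_y)+C\ell+\alpha|x-y|/(\beta L)\qquad\text{for every }y .
\end{equation}
Note that $\|\bar f_y-f_y\|\lesssim\alpha^{-2}$.

\emph{Step 2: the width of the weight.} We have
\[
\tfrac12\alpha^2\|f_y-f_0\|^2\le N_0+N_y=2N_0+\alpha\xi(f_y-f_0).
\]
We multiply by $\theta_y$ on both sides and integrate over $y$. The IMS formula and \eqref{grad} give
\[
\tfrac12\alpha^2\cV\le2N_0+\tfrac12\beta^2\cV'+\Lambda-\alpha\xi(f_0).
\]
Now use \eqref{gibbs} with $y=0$, the bound $\alpha\xi(\bar f_0-f_0)\lesssim N_0+1$, and $\beta\ll\alpha$. This yields
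\begin{equation}\label{V}
\alpha^2\cV\lesssim\mathcal B+\ell,\qquad\mathcal B:=N_0+\alpha|x|/(2\beta L).
\end{equation}

\emph{Step 3: coercivity.} Let $\mathcal K=N+\Lambda+\alpha^2\|f_0\|^2$. We show that for a small constant $c>0$,
\begin{equation}\label{coer}
H\ge\eP+c\alpha^{-2}\mathcal K-C\alpha^{-2}\ell .
\end{equation}
An IMS localization in $x$ costs $CL^{-2}$. By translation invariance we may thus assume that the electron is confined to the ball $B_L$. For normalized $\psi\in H^1_0(B_L)$, choose $y(\psi)\in\alpha^{-2}\mathbb Z^3\cap B_{2L}$ and a phase that minimize $d(\psi)=\|\psi-e^{i\vartheta}\varphi_0(\cdot-y(\psi))\|_1$. Then
\begin{equation}\label{dpsi}
\mathcal E(\psi)\ge\eP+c_0'd(\psi)^2-C\alpha^{-4},\qquad\big\||\psi|^2-\varphi_0(\cdot-y(\psi))^2\big\|_{W^{1,1}}\lesssim d(\psi).
\end{equation}
For the first bound, note that if the best center in $\R^3$ lies outside $B_{2L-1}$, then the distance to all minimizers is at least $\frac12\|\psi\|_1\gtrsim d(\psi)$. The second bound and the Sobolev and Hardy--Littlewood--Sobolev inequalities give $\|\sigma(\psi)-f_{y(\psi)}\|\lesssim d(\psi)$.

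Write $\bar f=\bar f_{y(\psi)}$. By \eqref{gibbs}, we have $H-c\alpha^{-2}\mathcal K\ge(1-c)\alpha^{-2}N+U-C\alpha^{-2}\ell$, where
\[
U(\xi)=\inf_\psi\Big(\|p\psi\|^2+\alpha^{-1}\xi\big(\sigma(\psi)-c\bar f\big)-c\|\bar f\|^2\Big).
\]
Put $b=2\alpha^2/(1-c)$. By the logarithmic Sobolev inequality, \eqref{coer} follows once we show
\begin{equation}\label{laplace}
\E\,e^{-bU}\le\alpha^Ce^{-b\eP}.
\end{equation}
Let $X_\psi=-b\alpha^{-1}\xi(\sigma(\psi)-c\bar f)$. Expanding the square gives
\[
-bU=\sup_\psi\Big(X_\psi-\tfrac12\E X_\psi^2-b\big(\mathcal E(\psi)-\tfrac c{1-c}\|\sigma(\psi)-\bar f\|^2\big)\Big).
\]
For small $c$, the inner bracket is at least $\eP+\frac12c_0'd(\psi)^2-C\alpha^{-4}$.

We split the set of all $\psi$ into classes on which $y(\psi)$ is fixed and $2^j\le1+\alpha d(\psi)<2^{j+1}$. Let $S=\sup_{x\in B_L}(|\xi(G^0_x)|+|\xi(G^1_x)|)$. Both fields are stationary, with H\"older continuous covariance, so $\E S\lesssim\sqrt{\ln\alpha}$ by Dudley's entropy bound. If $\psi$ and $\psi'$ lie in the same class, an integration by parts and \eqref{dpsi} give $|X_\psi-X_{\psi'}|\lesssim2^jS$. By Vitale's inequality, this class contributes at most
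\[
\exp\big(-b\eP-c'4^j+C2^j\sqrt{\ln\alpha}\big)
\]
to $\E\,e^{-bU}$, with $c'>0$. The sum over $j$ and over the polynomially many values of $y$ gives \eqref{laplace}.

\emph{Step 4: conclusion.} Both sides of \eqref{coer} are translation invariant, so the inequality also holds in the fiber $P=0$. Since $E_\alpha\le\eP$, we get $\la\mathcal K\ra_{\Psi_\alpha}\lesssim\ell$. Let $\Phi=J\Psi_\alpha$. The IMS formula and \eqref{V} give
\[
\la\mathcal B\ra_\Phi=\la\mathcal K+\tfrac14\beta^2\cV'\ra_{\Psi_\alpha},\qquad
\la\cV'\ra_{\Psi_\alpha}=\la\|f_0-[f]\|^2\ra_\Phi\lesssim\alpha^{-2}(\la\mathcal B\ra_\Phi+\ell).
\]
Hence $\la\mathcal B\ra_\Phi\lesssim\ell$ and $\la\cV'\ra_{\Psi_\alpha}\lesssim\alpha^{-2}\ell$. The IMS formula for $H$ now gives
\[
\la H\ra_\Phi-E_\alpha\le L^{-2}+\tfrac14\alpha^{-2}\beta^2\la\cV'\ra_{\Psi_\alpha}=o(\alpha^{-2}).
\]
So $\Phi$ is a localized ground state.

For \eqref{comm}, put $\widetilde\nabla=\nabla+\alpha f_0$, and note that $N-N_0$ commutes with $\theta_0$. The terms in \eqref{comm} that contain $\nabla_x\theta_0$ are $O(L^{-1}\|\psi\|_\cQ\|\Xi\|_1)$. The remaining terms are
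\[
\alpha^{-2}\big(\la(\nabla\theta_0)\psi,\widetilde\nabla\Xi\ra-\la\theta_0\widetilde\nabla\psi,(\nabla\ln\theta_0)\Xi\ra\big).
\]
We have $\|\theta_0\widetilde\nabla\psi\|\lesssim\alpha\|\psi\|_\cQ$. By \eqref{grad}, the last display is therefore bounded by
\[
C\alpha^{-2}\beta\,\|\psi\|_\cQ\big(\|N_0^{1/2}\Xi\|+\alpha\|\cV^{1/2}\Xi\|\big).
\]
The two bounds in \eqref{comm} follow from $\cV\lesssim1$ and from \eqref{V}, respectively.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
Let $Q=1-|\varphi_0\ra\la\varphi_0|$ and $\phi=\phi(G_x-f_0)$. Note that $(1-Q)\phi(1-Q)=0$. Let $(\tau_j,e_j)$ be the eigenvalues and real eigenfunctions of $K$, and let $q_j=\phi(e_j)$ and $k_j=\frac12\phi(ie_j)$. Then $A=\frac14\sum\tau_jq_j^2$, so
\begin{equation}\label{bog}
N-A=\sum_j\big(k_j^2+\tfrac14(1-\tau_j)q_j^2-\tfrac12\big),\qquad e_{\rm B}:=\inf\operatorname{spec}(N-A)=\tfrac12\sum_j\big(\sqrt{1-\tau_j}-1\big).
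\end{equation}
For a fixed $\eta$ with finitely many phonons, the trial state $(1-\alpha^{-1}R\phi)\,\varphi_0\otimes\eta$ has energy $\la\widetilde H\ra=\alpha^{-2}\la N-A\ra_\eta+O(\alpha^{-3})$. Hence
\begin{equation}\label{upper}
E_\alpha\le\eP+\alpha^{-2}e_{\rm B}+o(\alpha^{-2}).
\end{equation}

Let $\Phi=W_0^*\Phi_\alpha$. By \eqref{LY} we have $|\la\phi\ra_\Phi|\lesssim\|Q\Phi\|_1\|(N+1)^{1/2}\Phi\|$. Moreover $\|Q\Phi\|_1^2\lesssim\la h\ra_\Phi$. So \eqref{lgs} gives $\|Q\Phi\|_1^2\lesssim\alpha^{-2}\ell$.

Choose smooth functions with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,\frac12]$ and $\chi_1=0$ on $[1,\infty)$. Put $\Phi_i=\chi_i(N/m)\Phi$. Then $\|\Phi_2\|^2\lesssim\ell/m\to0$. Only $\alpha^{-1}\phi$ contributes to the IMS error of this decomposition. By \eqref{LY}, this error is $O(\alpha^{-1}m^{-3/2}\|Q\Phi\|_1)=o(\alpha^{-2})$. Since $H\ge E_\alpha$ on $\Phi_2$, we get
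\[
\la\widetilde H\ra_{\Phi_1}\le(E_\alpha-\eP)\|\Phi_1\|^2+o(\alpha^{-2}).
\]
Write $\Phi_1=\varphi_0\otimes\eta+Q\Phi_1$. We have $\alpha^{-1}|\la\phi\ra_{Q\Phi_1}|\lesssim\alpha^{-3}\ell\sqrt m=o(\alpha^{-2})$. Completing the square in $Q\Phi_1$ gives
\[
\la\widetilde H\ra_{\Phi_1}\ge\alpha^{-2}\la N-A\ra_\eta-o(\alpha^{-2}).
\]
Localized ground states exist by Lemma \ref{lem1}. So these two bounds and \eqref{upper} give $E_\alpha=\eP+O(\alpha^{-2})$. They also give $\la N-A-e_{\rm B}\ra_\eta\to0$.

Put $\eta_\alpha=\eta/\|\eta\|$. The frequencies $\sqrt{1-\tau_j}$ with $\tau_j\ne1$ are bounded below by a positive constant. Therefore the reduced state of $\eta_\alpha$ on the modes orthogonal to $\ker(1-K)$ converges in trace norm to the ground state of the corresponding oscillators in \eqref{bog}. In this state the $q_j$ are independent centered Gaussians with variances $(1-\tau_j)^{-1/2}$. Since $\fj\perp\ker(1-K)$, the lemma follows.
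\end{proof}

\sub{2.5}{Proofs of Lemmas \ref{lem3} and \ref{lem4}}

\begin{proof}[Proof of Lemma \ref{lem3}]
Throughout, $0\le s\le s_1$.

\emph{Step 1: reduction to six modes.} Let $\Xi_s=e^{-is(k^2+\alpha M(q))}\Xi$. The commutators $[k,M(q)]$ are constant matrices, and $[k^2,q]=-2ik$. We differentiate the norms of monomials in $q$ and $k$ applied to $\Xi_s$. By induction, each factor $k$ costs at most $C\alpha s_1$, and each factor $q$ costs at most $C\alpha s_1^2=C\alpha^{2\delta}$.

Put $\phi=\phi(G_x-f_0)$, $N'=N-k^2$ and $\Xi_s'=-\alpha^{-1}R_\Delta\phi\,\Xi_s$. Since $\Pi\phi\Pi=M(q)$,
\[
\big(\alpha^2(\widetilde H-\Delta)-i\partial_s\big)(\Xi_s+\Xi_s')=N'(\Xi_s+\Xi_s')+\alpha\phi\,\Xi_s'+\alpha^{-1}R_\Delta\big([\phi,k^2]+\alpha\phi M(q)\big)\Xi_s .
\]
The part of $\phi$ in $\fj$ is linear in $q$, with coefficients bounded in $x$. The rest is controlled by \eqref{LY} and $N_\perp\le\alpha^\delta$. So the right side is $O(\alpha^{4\delta})$ in $\|\cdot\|_{-1}$, and $\|\Xi_s'\|_1\lesssim\alpha^{-1+2\delta}$. The exact solution is bounded in $\|\cdot\|_1$ by conservation of energy. Differentiating its squared distance to $\Xi_s+\Xi_s'$ gives
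\[
\|e^{-i\alpha^2s_1(\widetilde H-\Delta)}\Xi-\Xi_{s_1}\|^2\lesssim s_1\alpha^{4\delta}.
\]

\emph{Step 2: passing the crossings.} We drop the factor $\eta_\perp$ and identify $\operatorname{ran}\Pi$ with $\mathbb C^3$. We write $n=n(q)$ and $P^\perp=1-nn^{\mathsf T}$. By \eqref{kappa}, $\|F_n\|^2=\kappa_1+\kappa_2$ is constant and $M(F_n)=\|F_n\|^2-\kappa_1P^\perp$. We insert the ansatz
\[
e^{i\alpha^2s^3\|F_n\|^2/6}\,e^{-isk^2/2}\,e^{-i\alpha s\gamma(q)}\,w_s,\qquad\operatorname{supp}w_s\subset U,
\]
into the equation for $\Xi_s$. Using $e^{isk^2/2}qe^{-isk^2/2}=q+sk$ and $\nabla\gamma=F_n$, we find the equation
\begin{equation}\label{weq}
i\partial_sw_s=\big(\alpha B_s+\alpha s\,\mathcal T+\tfrac12k^2\big)w_s,
\end{equation}
where
\[
B_s=M(q)-\gamma(q)+\kappa_1\alpha s^2P^\perp,\qquad\mathcal T=M(k)-\tfrac12(k\cdot F_n+F_n\cdot k).
\]
Let $w^0=n\chi$. Then $B_sw^0=0$. Moreover $n^{\mathsf T}\mathcal Tw^0=0$. Indeed, $n^{\mathsf T}\nabla n=0$, and the symmetry of $F^{ab}$ gives $n^{\mathsf T}M(k)\,n\chi=\frac12(k\cdot F_n+F_n\cdot k)\chi$.

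With $\epsilon=\alpha^{-1/5}$, put $w^1_s=-s(B_s-i\epsilon)^{-1}\mathcal Tw^0$. The residual of $w^0+w_s^1$ in \eqref{weq} is
\[
-i\epsilon\alpha s(B_s-i\epsilon)^{-1}\mathcal Tw^0+(\alpha s\,\mathcal T-i\partial_s)w_s^1+\tfrac12k^2(w^0+w_s^1).
\]
We estimate it up to powers of $\ln\alpha$. On $\operatorname{ran}P^\perp$ the eigenvalues of $B_s$ are $\gamma'(q)-\gamma(q)+\kappa_1\alpha s^2$, where $\gamma'$ is one of the other two eigenvalues of $M(q)$. The gradient of $\gamma'-\gamma$ does not vanish. Hence the first term has $L^2$ norm $O(\alpha s\sqrt\epsilon)$. The second term is $O(\alpha^{2\delta}\epsilon^{-2})$, and the third is $O(1+s\epsilon^{-3})$.

The integral of these bounds over $[0,s_1]$ is $O(\alpha^{-1/10+3\delta})$. Also $w^1_0=0$ and $\|w^1_{s_1}\|=O(s_1/\epsilon)$. Duhamel's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4}]
Write $\psi_s=\psi_n(s)$. By \eqref{ad}, and up to a phase, $\Phi_s$ solves $i\partial_s\Phi_s=\alpha^2L_s\Phi_s$ with
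\[
L_s=h_s+\cN+\alpha^{-1}\phi(G_x-\sigma(\psi_s)).
\]
Let $\mathcal D=\partial_s+i\alpha^2[L_s,\cdot\,]$ be the Heisenberg derivative, and let $\mathcal I=(2\alpha)^{-1}\phi\big(i(G_x-\sigma(\psi_s))\big)$. A direct computation gives
\begin{equation}\label{DY}
\mathcal D\cY_s=-2s^{-3}(\cN_\perp+|v|^2)-8s^{-5}|u|^2+(4s^{-4}-2s^{-2})\re(u\cdot v)-2s^{-2}\mathcal I .
\end{equation}
The operator $\cY_s$ is a sum of harmonic oscillators with level spacings $O(\alpha^{-2}s^{-3})$. So $u$, $v$ and the field operators on $\F_\perp$ are sums of ladder operators, each of which shifts $\cY_s$ by at most this amount.

Let $r_0\le r\lesssim r_0$. For $s\ge s_1$, the spacings are much smaller than $r^2$. On the subspace $\cY_s\lesssim r^2$ we thus have the following bounds, also for products and for the ladder parts:
\begin{equation}\label{sizes}
u=O(s^2r),\qquad v=O(sr),\qquad\cN=O(s^2r^2),\qquad\alpha^{-1}\phi(f)=O(sr\|f\|).
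\end{equation}
By \eqref{LY}, both $\alpha^{-1}\phi(G_x)$ and $\mathcal I$ are $O(sr)$ there, as maps from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$.

\emph{Step 1: the force on the field.} Let $\|\Phi\|\lesssim1$ and $\cY_s\le2r^2$ on $\Phi$. Assume that $\fe:=\|\widehat H_s\Phi\|_{-1}\le1$. We show that
\begin{equation}\label{key}
\la\mathcal D\cY_s\ra_\Phi\le C\big(r^2+r^3/s\big)\|\Phi\|^2+Cs^{-3}\fe .
\end{equation}
By \eqref{Hs} and \eqref{sizes}, $\|h_s\Phi\|_{-1}\lesssim\fe+sr\|\Phi\|_1$. It follows that $\|\Phi\|_1\lesssim\|\Phi\|+\fe$, and then that
\begin{equation}\label{hs}
\|h_s\Phi\|_{-1}\lesssim sr\|\Phi\|+\fe .
\end{equation}
Let $P$ be the projection onto $\psi_s$, so that $P\mathcal IP=0$. Fix a small $s_*>0$. For $s\ge s_*$ the gap of $h_s$ is bounded below, and \eqref{hs} bounds $\|(1-P)\Phi\|_1$. Hence $|\la\mathcal I\ra_\Phi|\lesssim r^2\|\Phi\|^2+\fe$, and \eqref{key} follows from \eqref{DY} and \eqref{sizes}.

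Now let $s\le s_*$. Let $P'$ be the projection onto the other two levels that emerge from the triplet, and let $P''=1-P-P'$. Choose coordinates in which $n$ is the third axis. By \eqref{taylor}, the potential in $h_{z_n(s)}$ has changed by $-s^2\la G_x,F_n\ra+O(s^3)$. So by \eqref{kappa}, $h_s=\kappa_1s^2+O(s^3)$ on $\operatorname{ran}P'$. This space has a real orthonormal basis $\psi_s^1,\psi_s^2$ within $O(s^2)$ of $\psi^1,\psi^2$ in $\|\cdot\|_1$, and $\psi_s$ is equally close to $\psi^3$. On $\operatorname{ran}P''$ the gap is of order one, so \eqref{hs} gives
\begin{equation}\label{Ppp}
\|P''\Phi\|_1\lesssim sr\|\Phi\|+\fe .
\end{equation}

Next we project \eqref{Hs} with $P'$. The matrix elements of $G_x+z_n(s)$ between the three vectors $\psi^1_s,\psi^2_s,\psi_s$ are $F^{ab}+\delta_{ab}O(s)+O(s^2)$. Moreover $\alpha^{-1}\phi(F^{ab})=2u\cdot F^{ab}$, and $F^{13},F^{23}$ are orthogonal with norm $\sqrt{\kappa_1/2}$. By \eqref{sizes} and \eqref{Ppp} we obtain
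\[
\big(\kappa_1s^2-Cs^2(s+r)\big)\|P'\Phi\|\le\sqrt{2\kappa_1}\,\|u\Phi\|+C(s^3r+s^2r^2)\|\Phi\|+C\fe .
\]
Therefore
\begin{equation}\label{Pp}
\|P'\Phi\|\le\sqrt{2/\kappa_1}\;s^{-2}\|u\Phi\|+C(sr+r^2)\|\Phi\|+Cs^{-2}\fe .
\end{equation}

We now expand $\la\mathcal I\ra_\Phi$ in $P$, $P'$ and $P''$. Since $\la\psi^a_s,\mathcal I\psi_s\ra=v\cdot F^{a3}+O(s^3r)$ for $a=1,2$, the cross term between $P$ and $P'$ is at most
\[
2\|P'\Phi\|\big(\sqrt{\kappa_1/2}\,\|v\Phi\|+Cs^3r\|\Phi\|\big).
\]
The term with two factors $P'$ is $O(sr\|P'\Phi\|^2)$. The terms containing $P''$ are $O(sr\|P''\Phi\|_1\|\Phi\|_1)$. With \eqref{Ppp} and \eqref{Pp} this gives
\[
|\la\mathcal I\ra_\Phi|\le2s^{-2}\|u\Phi\|\|v\Phi\|+C(s^2r^2+sr^3)\|\Phi\|^2+Cs^{-1}\fe .
\]
We insert this into \eqref{DY}. The terms of order $r^2/s$ are bounded by
\[
-2s^{-3}\|v\Phi\|^2+8s^{-4}\|u\Phi\|\|v\Phi\|-8s^{-5}\|u\Phi\|^2=-2s^{-3}\big(\|v\Phi\|-2s^{-1}\|u\Phi\|\big)^2\le0 .
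\]
All other terms are bounded by the right side of \eqref{key}.

\emph{Step 2: the Gronwall argument.} With a large constant $C_1$, let
\[
r(s)=r_0\exp\big(C_1s+\sqrt{r_0}\,\ln(s/s_1)\big).
\]
Then $r_0\le r(s)\lesssim r_0$, and $\dot r/r=C_1+\sqrt{r_0}/s$ dominates the factor $C(1+r/s)$ from \eqref{key}. Put $\mathcal X=\cY_s/r(s)^2$. Let $g$ be zero on $(-\infty,1]$ and one on $[2,\infty)$, with $g'=\chi^2$ for a smooth function $\chi$.

We split $\mathcal D\mathcal X$ into its finitely many ladder components. Each of them shifts $\mathcal X$ by at most $\tau=C\alpha^{-2}s^{-3}r^{-2}$. By \eqref{sizes}, each is $O(1/(sr))$ on the subspace $\mathcal X\lesssim1$, as a map from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. In $\mathcal Dg(\mathcal X)$, a component is multiplied by the divided difference of $g$ between the two values $X,X'$ of $\mathcal X$ that it connects. This divided difference equals $\chi(X)\chi(X')+O(\tau)$, and it vanishes unless $X,X'\lesssim1$. Since $\|\Phi_s\|_1\lesssim1$, we conclude that
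\[
\frac d{ds}\la g(\mathcal X)\ra_{\Phi_s}\le\la\mathcal D\mathcal X\ra_{\chi(\mathcal X)\Phi_s}+C\alpha^{-2}s^{-4}r^{-3}.
\]
The same expansion gives $\|[\widehat H_s,\chi(\mathcal X)]\Phi_s\|_{-1}\lesssim\alpha^{-2}/(sr)$. The operator $\cN$ is bounded on the range of $\chi(\mathcal X)$. So \eqref{sharp} shows that $\Phi=\chi(\mathcal X)\Phi_s$ satisfies $\fe\lesssim\alpha^{-1+\delta}$.

We have $\mathcal D\mathcal X=r^{-2}\mathcal D\cY_s-2(\dot r/r)\mathcal X$, and $\mathcal X\ge1$ on $\Phi$. By the choice of $r$, the second term absorbs the first term on the right of \eqref{key}. Therefore
\[
\frac d{ds}\la g(\mathcal X)\ra_{\Phi_s}\lesssim r_0^{-2}\alpha^{-1+\delta}s^{-3}+r_0^{-3}\alpha^{-2}s^{-4}.
\]
The integral of the right side from $s_1$ to $T'$ is $O(\alpha^{-\delta/2})$. This proves the lemma.
\end{proof}

\sub{2.6}{Proofs of Proposition \ref{prop} and Corollaries \ref{corA} and \ref{corB}}

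\begin{proof}[Proof of Proposition \ref{prop}]
The potential in $h$ is $-\varphi_0^2*|x|^{-1}$. It is radial and has an attractive Coulomb tail, so there are infinitely many eigenvalues in each angular momentum sector. Its Laplacian $4\pi\varphi_0^2$ is positive. For such a potential, the second level with angular momentum $0$ lies strictly above the first level with angular momentum $1$ \cite{BGM}. The lowest levels with angular momentum at least $2$ lie higher as well, because of the centrifugal term. So the first excited level is a triplet, and its $\varrho$ has a fixed sign. Since $\varphi_0$ is radially decreasing, $\la\psi^1,\partial_1\varphi_0\ra\ne0$.

Now fix a triplet and an axis $n$. Consider the fields that are invariant under all orthogonal maps preserving the axis. Consider the electron wave functions that are invariant under the orthogonal maps fixing the vector $n$, and odd under the reflection in $n^\perp$. In this class $\Delta$ is a simple eigenvalue of $h$, with eigenfunction $\psi^n$. By analytic perturbation theory, the eigenfunction and its $\sigma$ depend smoothly on $z\in L^2$, and $\sigma$ is again an invariant field. So \eqref{ad} is a smooth ordinary differential equation on the invariant fields, and it has a unique local solution.

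This solution satisfies \eqref{taylor}. By \eqref{kappa} and first order perturbation theory, the other two levels of the triplet lie $\kappa_1s^2+O(s^3)$ above $\lambda_s$. Thus $\lambda_s$ is simple and isolated in the full space for small $s>0$. We let $[0,T)$ be the maximal interval on which the solution exists and keeps this property. The derivative of $\lambda_s+\|z\|^2$ is $2\re\la\sigma(\psi)+z,\dot z\ra=0$.

Rotation covariance follows from uniqueness, and it implies continuity in $n$. If $z_n(s)=z_{n'}(s)$ for two different axes, then $\psi_n(s)=\pm\psi_{n'}(s)$. This function is invariant under the rotations about both axes, so it is radial. That contradicts its oddness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
The operator $K$ commutes with rotations, so the law of $M$ is invariant under conjugation by rotations. This gives the form of the covariance. It also gives $\E\,g(M)=\frac13\E\operatorname{Tr}g(M)$ times the identity, which identifies the limit. Wick's rule yields
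\[
\tfrac13\E\operatorname{Tr}M^2=4c_1+c_2,\qquad\tfrac13\E\operatorname{Tr}M^4=38c_1^2+24c_1c_2+3c_2^2 .
\]
The value of the fourth cumulant follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
With $f=0$, \eqref{main} states that the reduced density matrices converge weakly. The limit has trace one, so they converge in trace norm. The functions $\psi_n(s)$ for different axes are not proportional, by the last argument in the proof of Proposition \ref{prop}. Since $\nu$ has no atoms, the limit is not pure.

If $\rho$ is rotation invariant, then each $n_j(q)$ is uniformly distributed, and $\nu=3|n\cdot\se|^2dn$.

Finally, by Lemma \ref{lem2}, $\Pi(\se\cdot p)\Phi_\alpha$ is asymptotically equal in norm to $\la\psi^1,p_1\varphi_0\ra\,\psi^\se\otimes W_0\eta_\alpha$. The coefficient is nonzero by Proposition \ref{prop}. The vectors $\eta_\alpha$ satisfy the assumptions of Theorem \ref{thmB}, with the rotation invariant law $\rho=\rho_K$.
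\end{proof}

\end{document}
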